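\documentclass{amsart}
\usepackage{amssymb,amsfonts}
\usepackage{mathtools}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\bK}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\frb}{\mathfrak{b}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sO}{\mathsf{O}}
\newcommand{\GC}{\mathrm{GC}}
\newcommand{\GRT}{\mathrm{GRT}}
\newcommand{\LBA}{\mathrm{LBA}}
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\lw}{\mathrm{lw}}
\newcommand{\dc}{/\!/}

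\title{Necklace Lie bialgebras and the non-uniqueness of quantization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that inequivalent universal quantizations of Lie bialgebras send the necklace Lie bialgebra on countably many letters to non-isomorphic Hopf algebras. Thus the Grothendieck-Teichm\"uller group has a free orbit on isomorphism classes of Lie bialgebras over a power series ring. Fourteen letters suffice to obtain infinitely many different quantizations. We also show that the cohomology of Kontsevich's graph complex embeds in the adjoint cohomology of the necklace Lie algebra. The proofs use dual contractions of ribbon graphs.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Given $N \in \{1,2,\ldots,\infty\}$, let $L_N$ be the vector space spanned by the cyclic words $|a_1 \ldots a_r|$ in $N$ pairs of letters $p_i,q_i$, including the empty word $|1|$. Let $\omega$ be the skew-symmetric pairing on letters whose only non-zero values are $\omega(p_i,q_i) = -\omega(q_i,p_i) = 1$. The \emph{necklace Lie bialgebra} is $L_N$ with the operations
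\begin{equation} \label{necklace_ops}
\begin{split}
\bigl[ \, |a_1 \ldots a_r| \, , \, |b_1 \ldots b_s| \, \bigr] \, &= \, \sum_{i,j} \, \omega(a_i,b_j) \, |a_{i+1} \ldots a_{i-1} b_{j+1} \ldots b_{j-1}| \\
\delta \, |a_1 \ldots a_r| \, &= \, \sum_{i<j} \, \omega(a_i,a_j) \, |a_{i+1} \ldots a_{j-1}| \wedge |a_{j+1} \ldots a_{i-1}|
\end{split}
\end{equation}
The bracket goes back to \cite{Kon93, Gin01, BL02} and the cobracket to \cite{Sch05}. This is an ordinary Lie bialgebra over a field $\bK$ of characteristic zero, with no homological grading.

Etingof and Kazhdan \cite{EK96, EK98}, answering questions of Drinfeld \cite{Dri92}, showed that every Lie bialgebra $\frb$ has a quantization $Q(\frb)$ given by universal formulas. Their construction depends on a choice, and universal quantizations are in fact not unique. By theorems of Willwacher and Merkulov--Willwacher \cite{Wil15b, MW18, MW20}, their equivalence classes form a torsor over the Grothendieck-Teichm\"uller group $\GRT_1$, as do Drinfeld associators.

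This leaves open whether the quantum group attached to a given Lie bialgebra depends on the choice. If $Q$ and $Q'$ are inequivalent, then no universal formula gives an isomorphism $Q(\frb) \cong Q'(\frb)$, but there might still be an isomorphism for each $\frb$ separately. For a symmetrizable Kac-Moody algebra, for example, every associator gives the Drinfeld-Jimbo quantum group \cite{EK08}. We know of no earlier example of a Lie bialgebra on which two universal quantizations differ. The parallel question for Poisson brackets is posed in \cite{Kis19, JK25}. Our main result is that one Lie bialgebra separates all universal quantizations.

\begin{thm} \label{quant_intro}
\begin{enumerate}
\item Let $Q$ and $Q'$ be universal quantizations. If $Q(L_\infty)$ and $Q'(L_\infty)$ are isomorphic as Hopf algebras over $\bK[[\hbar]]$, then $Q$ and $Q'$ are equivalent.
\item There is a family $(Q_t)_{t \in \bK}$ of universal quantizations such that, for each $N \geq 7$, the Hopf algebras $Q_t(L_N)$ are pairwise non-isomorphic.
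\end{enumerate}
\end{thm}

This follows from a statement about Lie algebra cohomology. Let $H^k(\GC_2)_g$ be the cohomology of Kontsevich's graph complex in degree $k$ and loop order $g$. For $k=0$ these are the graded pieces of the Lie algebra of $\GRT_1$ \cite{Wil15a}. A class in $H^k(\GC_2)_g$ determines a universal class in the deformation complex of any Lie bialgebra $\frb$, and hence a class in the Lie algebra cohomology $H^{k+2}(\frb,\frb)$ (see Section \ref{oriented_sec}).

\begin{thm} \label{cohom_intro}
For $g \geq 2$, $k \geq 0$ and $N \geq 2g+k+1$, the map
\begin{equation*}
H^k(\GC_2)_g \, \longrightarrow \, H^{k+2}(L_N,L_N)
\end{equation*}
is injective.
\end{thm}

Our constructions are related to Yeung's theory of ribbon dioperads and modular ribbon properads \cite{Yeu22}. The Lie algebra $L_N$ is the colimit total object of an endomorphism ribbon dioperad, so that its bracket is the contraction of one edge between two ribbon corolla. To contract a set of edges that contains cycles, \cite{Yeu22} uses a \emph{dual contraction}, in which the new vertices are the boundary circles of the contracted subgraph. The dual contraction of one loop is the cobracket. Hence a universal formula is evaluated on $L_N$ by dually contracting the edges of a ribbon graph one at a time.

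The circles that appear in this process are the edges of an oriented graph, the Reeb graph. They are also disjoint curves on a surface, and so they determine a tropical curve. This gives maps from each row to the next in the following table:
\begin{center}
\begin{tabular}{l | l | l}
Generators & Ordered set & Related to \\
\hline
Ribbon graphs & edges & Lie algebra chains of $L_N$ \\
\hline
Oriented graphs & vertices & universal formulas for Lie bialgebras \\
\hline
Tropical curves & edges & the graph complex $\GC_2$
\end{tabular}
\end{center}
We show that the composition is surjective on homology, using theorems of Harer \cite{Har86} and Chan--Galatius--Payne \cite{CGP21}. The last two rows have homology of the same dimension by \cite{Wil15b}, and Theorem \ref{cohom_intro} follows.

The closest earlier work is \cite{MW15}. There, Merkulov and Willwacher express \eqref{necklace_ops} as a map to a prop of ribbon graphs, and obtain a map from the oriented graph complex to the ribbon graph complex. Our map $\rho$ in Section \ref{Reeb_sec} is the transpose of one component of theirs. Its relation to \cite{CGP21} was conjectured by Andersson, Willwacher and \v{Z}ivkovi\'c \cite{AWZ20}, and has been studied by other methods by Kalugin \cite{Kal22}. We give a direct proof of the case that we need, and claim no priority for that comparison. These works concern complexes of universal operations. Theorems \ref{quant_intro} and \ref{cohom_intro} concern a fixed Lie bialgebra, where an isomorphism or a coboundary may come from an arbitrary linear map. To exclude these, we use Kontsevich's construction of Lie algebra cycles from graphs \cite{Kon93}.

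\vspace{0.2cm}

\textbf{Conventions and notations.}
The field $\bK$ has characteristic zero, and all (co)homology has coefficients in $\bK$. Graphs are finite and connected, and may have multiple edges. The loop order of a graph is its first Betti number. We write $\mu$ for the bracket of a Lie bialgebra and $\delta$ for its cobracket. We write $\Sigma_g$ for the closed oriented surface of genus $g$, and $\Mod_g$, $\Mod_{g,1}$ for its mapping class groups without and with a marked point. In Sections \ref{necklace_sec}--\ref{tropical_sec}, we fix $g \geq 2$ unless stated otherwise.

\section{Necklace Lie bialgebras} \label{necklace_sec}

Let $W = \bK^N$ with $N$ finite. The endomorphism ribbon dioperad of $W$ assigns $\Hom(W^{\otimes a},W^{\otimes b})$ to an oriented ribbon corolla with $a$ inputs and $b$ outputs. This space has a basis given by writing a letter $p_i$ on each input and a letter $q_i$ on each output. Hence the colimit over all corolla is $L_N$, and the Lie bracket of \cite[\S 4]{Yeu22} is the one in \eqref{necklace_ops}. In this section, we describe the iterates of both operations in \eqref{necklace_ops}.

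For any Lie bialgebra $\frb$, the exterior algebra $\Lambda \frb$ carries two odd operators. One is the Chevalley-Eilenberg boundary $\partial_\mu$, which brackets two factors. The other is the derivation $\partial_\delta$ extending $\delta$. Put
\begin{equation*}
\partial \, := \, \partial_\mu + \partial_\delta
\end{equation*}
Then $\partial^2 = 0$ whenever $\frb$ is involutive, {\it i.e.,} whenever $\mu \circ \delta = 0$. This is the case for $L_N$ (see \cite{Sch05, MW15}). On $\Lambda L_N$, write $\partial = \sum_i \partial_i$, where $\partial_i$ consists of the terms that delete a letter $p_i$ and a letter $q_i$.

\begin{lem} \label{anticommute}
We have $\partial_i \partial_j + \partial_j \partial_i = 0$ for all $i,j$.
\end{lem}

\begin{proof}
Grade $\Lambda L_N$ by the number of occurrences of each letter. The identities are the homogeneous components of $\partial^2 = 0$.
\end{proof}

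\begin{defn}
A \emph{ribbon graph of type $g$} is a ribbon graph $R$ with no legs and with all vertices of valence at least $3$, whose thickening has genus $g$ and one boundary component. If $R$ has $m$ vertices, then it has $v = 2g-1+m$ edges. We cap off the boundary, and regard $R$ as embedded in $\Sigma_g$.

For a subset $X$ of the edge set $E(R)$, thicken the subgraph consisting of all the vertices and of the edges in $X$. Its boundary components are called the \emph{circles} of $X$. Each flag that is not part of an edge in $X$ is attached to one circle, and the flags on a circle are cyclically ordered. The \emph{dual contraction} $R \dc X$ is the ribbon graph with these circles as vertices, and with edge set $E(R) \setminus X$ ({\it cf.} \cite[\S 6]{Yeu22}).
\end{defn}

Adding an edge $e$ to $X$ attaches a band to the thickening. If the flags of $e$ lie on two circles of $X$, then these circles merge. If they lie on one circle, then it splits in two. The other circles are unchanged.

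A \emph{labelling} of $R$ consists of an injection $\iota$ of $E(R)$ into the set of indices of the letters, together with a choice, for each edge $e$, of one flag to carry $p_{\iota(e)}$. The other flag carries $q_{\iota(e)}$. We write $\partial_e := \partial_{\iota(e)}$. Each vertex of $R \dc X$ then spells a cyclic word. Denote by $w(R \dc X) \in \Lambda L_N$ the exterior product of these words, which is defined up to sign.

\begin{lem} \label{contraction_lemma}
For $e \notin X$, we have $\partial_e \, w(R \dc X) = \pm \, w(R \dc (X \cup \{e\}))$. All the other operators $\partial_i$ vanish on $w(R \dc X)$. Moreover, $w(R \dc E(R)) = \pm |1|$.
\end{lem}

\begin{proof}
The letters $p_{\iota(e)}$ and $q_{\iota(e)}$ occur once each if $e \notin X$, and no other letters occur. Hence $\partial_e \, w(R \dc X)$ has a single term. By \eqref{necklace_ops}, it merges two words or splits one word exactly as the band does. The last statement holds because $R$ has one boundary component.
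\end{proof}

Suppose that the edges of $R$ are ordered as $e_1,\ldots,e_v$. By Lemma \ref{contraction_lemma}, we may fix the sign of $w(R) \in \Lambda^m L_N$ by requiring
\begin{equation} \label{sign_norm}
\partial_{e_v} \cdots \partial_{e_1} \, w(R) \, = \, |1|
\end{equation}
By Lemma \ref{anticommute}, a permutation of the edges multiplies $w(R)$ by its sign, and for each edge $e_j$ that is not a loop we have
\begin{equation} \label{one_edge}
\partial_{e_j} \, w(R) \, = \, (-1)^{j-1} \, w(R/e_j)
\end{equation}

\begin{defn}
Let $\sR_v$ be spanned by the isomorphism classes of ribbon graphs of type $g$ with $v$ ordered edges, modulo the relation that a permutation of the edges acts by its sign. The boundary is $dR = \sum_j (-1)^{j-1} R/e_j$, where the sum is over the edges that are not loops.
\end{defn}

Fix $v = 2g-1+m \leq N$. For $R$ with at most $v$ edges, let $\overline{w}(R)$ be the average of $w(R)$ over all labellings with $\iota(E(R)) \subset \{1,\ldots,v\}$. This defines a linear map $\overline{w} : \sR_v \to \Lambda^m L_N$. Let $\epsilon : L_N \to \bK$ be the coefficient of the empty word.

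\begin{prop} \label{coboundary_prop}
Let $z \in \sR_v$ be a cycle. If $c : \Lambda^m L_N \to L_N$ is a coboundary in the Chevalley-Eilenberg complex of the adjoint representation, then $\epsilon ( c ( \overline{w}(z) ) ) = 0$.
\end{prop}

\begin{proof}
We have $\partial_\mu w(R) = \sum_e \partial_e w(R)$, where $e$ runs over the edges that are not loops. Each labelling of $R/e$ extends to $R$ in the same number of ways. Hence \eqref{one_edge} gives $\partial_\mu \overline{w}(z) = \overline{w}(dz) = 0$.

Let $c$ be the coboundary of an arbitrary linear map $f : \Lambda^{m-1} L_N \to L_N$. Then $c(\overline{w}(z))$ is the sum of $\pm f(\partial_\mu \overline{w}(z)) = 0$ and of terms of the form $[a,f(\ldots)]$, where $a$ is the word at a vertex of a graph occurring in $z$. Since $a$ has length at least $3$, and the bracket deletes only one of its letters, these terms do not involve the empty word.
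\end{proof}

\section{Oriented graph complexes} \label{oriented_sec}

An \emph{oriented graph} is a directed graph with no directed cycles, and in particular with no loops. A vertex is \emph{passing} if it has exactly one incoming and one outgoing edge. A \emph{linear extension} is a total order $\prec$ on the vertices in which every edge points from a smaller to a larger vertex. Denote by $\lambda(G)$ the number of linear extensions of $G$.

\begin{defn}
An oriented graph without legs is \emph{admissible} if all its vertices have valence at least $2$ and none is passing. Let $\sO_v$ be spanned by the isomorphism classes of admissible graphs of loop order $g$ with $v$ ordered vertices, modulo the relation that a permutation of the vertices acts by its sign. Any other directed graph is understood to be zero in $\sO_v$.

The boundary is $dG = \sum_e G/e$. To fix the sign of $G/e$, put the source and the target of $e$ in the first two places, and put the merged vertex in the first place. We write $\sO^v := \Hom(\sO_v,\bK)$ for the dual complex.
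\end{defn}

Up to a shift of degree, $\sO^\bullet$ is the loop order $g$ part of the oriented graph complex $\GC_3^{\mathrm{or}}$ of \cite{Wil15b, MW18}. Each $\sO^v$ is finite dimensional.

Let $\LBA(m,n)_g$ be the space of connected universal operations of loop order $g$ on Lie bialgebras, with $m$ inputs and $n$ outputs. It is spanned by trivalent oriented graphs with legs, whose vertices are brackets and cobrackets, modulo the axioms of a Lie bialgebra. Let $\Def_g^{m,n} \subset \LBA(m,n)_g$ consist of the operations that are skew-symmetric in the inputs and in the outputs. The \emph{universal deformation complex} is
\begin{equation*}
\Def_g \, := \, \bigoplus_{m,n \geq 1} \Def_g^{m,n}
\end{equation*}
graded by $m+n$. Its differential is the sum of the Chevalley-Eilenberg differential of the bracket, which raises $m$, and that of the cobracket, which raises $n$. Thus, for any Lie bialgebra $\frb$, evaluating the component with $n=1$ gives a chain map from $\Def_g$ to the Chevalley-Eilenberg complex $\Hom(\Lambda^\bullet \frb,\frb)$.

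For a trivalent oriented graph $G$ with legs, denote by $G^\circ$ the graph obtained by deleting the legs. Regard $\mu$ and $\delta$ as odd symmetric operations on $\frb[1]$, so that an ordering of the vertices of $G$ determines an operation $Z_G$. For $\Gamma \in \sO^v$, put
\begin{equation} \label{F_def}
F(\Gamma) \, := \, \sum_G \, \frac{\Gamma(G^\circ)}{|\Aut(G)|} \, Z_G \, \in \, \bigoplus_{m+n = v-2g+2} \Def_g^{m,n}
\end{equation}
The sum is over the isomorphism classes of such graphs $G$ of loop order $g$, with $v$ vertices and unlabelled legs. Each summand is independent of the ordering of the vertices. In other words, $F$ attaches legs in all the ways that make every vertex a bracket or a cobracket.

\begin{thm}[\cite{Wil15a, Wil15b, MW18}] \label{MW_thm}
\begin{enumerate}
\item For $g \geq 2$, there are isomorphisms $H^{2g+k+1}(\sO^\bullet) \cong H^k(\GC_2)_g$.
\item For $g \geq 2$, the map $F : \sO^\bullet \to \Def_g$ is a quasi-isomorphism, up to the shift of degree in \eqref{F_def}.
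\item The complex $\Def_1$ has no cohomology in degree $m+n=3$. The space $H^0(\GC_2)_3$ is non-zero, and is spanned by the tetrahedron.
\end{enumerate}
\end{thm}

Part (2) is stated in \cite{MW18} for the minimal resolution of the properad of Lie bialgebras, which we have projected to the properad itself. Other conventions change $F$ by non-zero factors that depend only on $(g,m,n)$, and these play no role below. For another proof of (1), see \cite{Ziv20}.

Let $v = 2g-1+m$. For $\Gamma \in \sO^v$, denote by
\begin{equation*}
c_\Gamma \, : \, \Lambda^m L_N \, \longrightarrow \, L_N
\end{equation*}
the value on $L_N$ of the component of $F(\Gamma)$ with one output. The map in Theorem \ref{cohom_intro} is $[\Gamma] \mapsto [c_\Gamma]$, for $m = k+2$.

We will use \eqref{F_def} in a form that involves no automorphism groups. The power $\partial^v$ is a sum of terms indexed by trivalent graphs $G$, possibly disconnected, together with a linear extension $\prec$ that records the order in which the vertices are applied. Let $\partial_{G,\prec}$ be the sum of the terms of isomorphism type $(G,\prec)$. Then
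\begin{equation} \label{F_ordered}
F(\Gamma) \, = \, \sum_{(G,\prec)} \, \frac{\Gamma(G^\circ,\prec)}{\lambda(G)} \, \partial_{G,\prec}
\end{equation}
where $G$ is connected of loop order $g$. Indeed, let $\Aut_0(G)$ be the group of automorphisms that fix every vertex. Then $\partial_{G,\prec} = Z_{G,\prec}/|\Aut_0(G)|$, and the linear extensions of $G$ fall into $\lambda(G) \, |\Aut_0(G)| / |\Aut(G)|$ isomorphism classes.

\section{Reeb graphs} \label{Reeb_sec}

Let $R$ be a ribbon graph of type $g$ with $m$ vertices and with $v$ ordered edges. Let $\prec$ be a second total order on $E(R)$, and let $\sgn(\prec)$ be its sign relative to the given one. Denote by $X_j$ the set of the first $j$ edges for $\prec$, and consider the sequence of dual contractions
\begin{equation*}
R = R \dc X_0 \, , \quad R \dc X_1 \, , \quad \ldots \, , \quad R \dc X_v
\end{equation*}

\begin{defn}
The \emph{Reeb graph} $G_\prec$ has vertex set $E(R)$. Each circle that occurs in this sequence gives an edge, directed from the step that creates it to the step that merges or splits it. The $m$ circles of $X_0$ give input legs, and the circle of $X_v$ gives an output leg.
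\end{defn}

Thus $G_\prec$ is a trivalent oriented graph with linear extension $\prec$. Every vertex is joined to the output by a directed path, so the graph is connected. It has $(3v-m-1)/2$ edges, and hence has loop order $g$.

If two consecutive vertices of $G_\prec$ are not adjacent, then they act on disjoint sets of circles, and exchanging them does not change the Reeb graph. Any two linear extensions of an oriented graph are related by such exchanges. Hence the total orders on $E(R)$ are partitioned into classes, each of which is the set of all linear extensions of one Reeb graph.

\begin{defn}
Let $\rho : \sR_v \to \sO_v$ be the map $\rho(R) := \sum_G G^\circ$, where the sum has one Reeb graph $G$ for each of these classes, and the vertices of $G^\circ$ are ordered by the given order on $E(R)$.
\end{defn}

\begin{prop} \label{evaluation_prop}
Let $v \leq N$. For $\Gamma \in \sO^v$ and $z \in \sR_v$, we have
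\begin{equation*}
\epsilon ( c_\Gamma ( \overline{w}(z) ) ) \, = \, \Gamma(\rho(z))
\end{equation*}
\end{prop}

\begin{proof}
Fix a ribbon graph $R$ and a labelling. By Lemma \ref{contraction_lemma}, the expansion of $\partial^v w(R)$ has one term for each total order $\prec$ on $E(R)$, and this term has type $(G_\prec,\prec)$. By Lemma \ref{anticommute} and \eqref{sign_norm}, its value is $\sgn(\prec) \, |1|$. Hence \eqref{F_ordered} gives
\begin{equation*}
\epsilon ( c_\Gamma ( w(R) ) ) \, = \, \sum_{\prec} \, \frac{\sgn(\prec) \, \Gamma(G_\prec^\circ,\prec)}{\lambda(G_\prec)}
\end{equation*}
The numerator is the value of $\Gamma$ on $G^\circ_\prec$ with the given order on $E(R)$. Each Reeb graph $G$ occurs $\lambda(G)$ times, so the sum is $\Gamma(\rho(R))$. This does not depend on the labelling.
\end{proof}

We now regard the circles as curves on $\Sigma_g$. A curve is \emph{essential} if it does not bound a disc.

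\begin{lem} \label{dichotomy}
\begin{enumerate}
\item If $G_\prec^\circ$ is not admissible, then for some $1 \leq j \leq v-1$ the essential circles of $X_{j-1}$ and of $X_j$ are the same up to isotopy, counted with multiplicity.
\item If $G_\prec^\circ$ is admissible, then the circles given by its edges are essential, and cut $\Sigma_g$ into pieces of genus zero with dual graph $G^\circ_\prec$. For $1 \leq j \leq v-1$, the essential circles of $X_j$ are given by the edges from $X_j$ to $E(R) \setminus X_j$.
\end{enumerate}
\end{lem}

\begin{proof}
Take each thickening slightly larger than the previous one. The circles then cut $\Sigma_g$ into a pair of pants for each vertex of $G_\prec$, and a disc for each leg.

Since $X_v$ has only one circle, the last step merges two circles, each of which carries a single flag. Neither is an input leg, because the vertices of $R$ have valence at least $3$. So the last vertex of $G^\circ_\prec$ has two incoming edges and no outgoing edge. A vertex that splits an input leg becomes a vertex with two outgoing edges and no incoming edge. Both kinds are allowed in an admissible graph. Hence $G^\circ_\prec$ fails to be admissible precisely when some step $j \leq v-1$ merges an input leg with another circle. The input leg bounds the disc around a vertex of $R$, so the merged circle is isotopic to the other one. This proves (1).

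For (2), glue each disc to the adjacent pair of pants. The pieces are then annuli and pairs of pants, and their dual graph is $G^\circ_\prec$. A union of such pieces has non-positive Euler characteristic, so no circle between them bounds a disc. The circles of $X_j$ are those that have been created and not yet used after $j$ steps. They are the edges in the statement, together with some input legs, which are not essential.
\end{proof}

\section{Tropical curves} \label{tropical_sec}

Let $\cC$ be the curve complex of $\Sigma_g$. Its points are the formal sums $\sum t_i \gamma_i$ of isotopy classes of disjoint essential simple closed curves, with $t_i \geq 0$ and $\sum t_i = 1$. The cone $C\cC$ consists of such sums with $\sum t_i \leq 1$.

The quotient $\Delta := \cC / \Mod_g$ is the moduli space of tropical curves of genus $g$ and volume $1$. The class of $\sum t_i \gamma_i$ is the dual graph of the curves $\gamma_i$, with edge lengths $t_i$, and with each vertex weighted by the genus of the corresponding piece of $\Sigma_g$. We write $C\Delta := C\cC/\Mod_g$. Let $\Delta^{\lw} \subset \Delta$ be the closed subspace of graphs that have a loop or a vertex of positive weight.

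Any graph of loop order $g$ with all valences at least $2$, and with non-negative edge lengths of sum $1$, determines a point of $\Delta$. Namely, contract the edges of length zero, record the loop order of each contracted component as a weight, and erase the bivalent vertices of weight zero by adding the two adjacent lengths.

\begin{thm}[\cite{CGP21}] \label{CGP_thm}
\begin{enumerate}
\item The space $\Delta^{\lw}$ has the homology of a point, and $\widetilde{H}^{2g+k-1}(\Delta) \cong H^k(\GC_2)_g$.
\item The space $\Delta$ is the dual complex of the boundary of the Deligne-Mumford compactification of $\cM_g$. The resulting map $\widetilde{H}^{j-1}(\Delta) \to H^j_c(\cM_g)$ is injective, with image the weight zero subspace.
\end{enumerate}
\end{thm}

We first map oriented graphs to $\Delta$. Let $G$ be an oriented graph of loop order $g$ with $v$ vertices, all of valence at least $2$, and let $\prec$ be a linear extension. For $1 \leq j \leq v-1$, consider the edges from the first $j$ vertices to the remaining ones. There is at least one, since $G$ is connected. Let $\ell_j$ be the length function of total length $1$ that is constant on these edges and zero on the others. Define a singular $(v-2)$-simplex in $\Delta$ by
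\begin{equation*}
\sigma_{G,\prec}(t_1,\ldots,t_{v-1}) \, := \, \Bigl( \, G \, , \, \sum_{j} t_j \ell_j \, \Bigr)
\end{equation*}
Denote by $S_\bullet$ the complex of normalized singular chains, in which degenerate simplices are zero. For $G \in \sO_v$, put
\begin{equation*}
\tau(G) \, := \, \sum_{\prec} \, \sgn(\prec) \, \sigma_{G,\prec} \, \in \, S_{v-2}(\Delta)
\end{equation*}
where the sum is over the linear extensions, and the sign is relative to the given order on the vertices.

\begin{lem} \label{tau_lemma}
The map $\tau : \sO_\bullet \to S_{\bullet-2}(\Delta,\Delta^{\lw})$ is a chain map.
\end{lem}

\begin{proof}
The face $t_j = 0$ of $\sigma_{G,\prec}$ occurs in its boundary with the sign $(-1)^{j-1}$. Let $a$ and $b$ be the vertices in places $j$ and $j+1$. There are three cases.

If $a$ and $b$ are not adjacent, then exchanging them gives another linear extension, with the opposite sign and with the same $\ell_i$ for $i \neq j$. The two faces cancel.

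If $a$ and $b$ are joined by at least two edges, then these edges have length zero on the face. They contain a cycle, so the face lies in $\Delta^{\lw}$.

If $a$ and $b$ are joined by exactly one edge $e$, then $G/e$ is an oriented graph with an induced linear extension, and the face is the corresponding simplex of $G/e$. Conversely, whenever $G/e$ has no directed cycles, each of its linear extensions arises exactly once in this way. Moving the pair $(a,b)$ to the front is an even permutation, while moving the merged vertex to the front has sign $(-1)^{j-1}$. Hence the signs agree with those in $dG$.

It remains to check that $G/e$ contributes nothing when it has a passing vertex. Such a vertex is in some place $i$ that is neither the first nor the last. Once it is erased, $\ell_{i-1}$ and $\ell_i$ become equal, so the simplex is degenerate.
\end{proof}

We next map ribbon graphs to $\Delta$. Mark a point on $\Sigma_g$, and let $\cA$ be the arc complex. Its simplices are the non-empty systems $S$ of essential, pairwise non-isotopic arcs based at the marked point, with disjoint interiors. A system \emph{fills} if its complement is a union of discs. The systems that do not fill form a subcomplex $\cA_\infty$.

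The graph dual to a filling system is a ribbon graph of type $g$. Deleting an arc contracts the dual edge if that edge is not a loop, and gives a simplex of $\cA_\infty$ otherwise. Hence, for simplicial chains, we have
\begin{equation} \label{arc_chains}
\sR_v \, = \, C_{v-1}(\cA,\cA_\infty)_{\Mod_{g,1}}
\end{equation}
If $S$ is dual to $R$, then we identify $S$ with $E(R)$. For $X \subsetneq S$, the circles of $X$ are then the boundary curves of a regular neighborhood of $S \setminus X$.

For any simplex $S$ of $\cA$, let $f(S) \in C\cC$ be the average of those boundary curves of a regular neighborhood of $S$ that are essential in $\Sigma_g$. Put $f(S) = 0$ if there are none, which happens precisely when $S$ fills. The curves that come from nested systems can be made disjoint. Hence $f$ extends linearly over the barycentric subdivision to a map of pairs
\begin{equation*}
f \, : \, (\cA,\cA_\infty) \, \longrightarrow \, (C\cC,\cC)
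\end{equation*}
which is equivariant with respect to $\Mod_{g,1} \to \Mod_g$.

\begin{thm}[\cite{Har86}] \label{Harer_thm}
The complex $\cA$ is contractible, and $f : \cA_\infty \to \cC$ is a homotopy equivalence.
\end{thm}

The second statement combines two equivalences from \cite[\S 3]{Har86} (see also \cite{Bro12}). The first goes from $\cA_\infty$ to the curve complex of the marked surface, and sends a chain of arc systems into the simplex spanned by all their essential boundary curves. The second forgets the marked point. Their composition and $f$ carry each barycentric simplex into the same simplex of $\cC$, so they are homotopic.

Let $\kappa$ be the composition
\begin{equation*}
H_v(\sR_\bullet) \, \xrightarrow{\, f_* \,} \, H_{v-1}(C\Delta,\Delta) \, \xrightarrow{\, \cong \,} \, \widetilde{H}_{v-2}(\Delta) \, \xrightarrow{\, \cong \,} \, H_{v-2}(\Delta,\Delta^{\lw})
\end{equation*}
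where the first map is defined through \eqref{arc_chains}, and the last is an isomorphism by Theorem \ref{CGP_thm}(1).

\begin{prop} \label{surjective_prop}
The map $\kappa$ is surjective.
\end{prop}

\begin{proof}
Consider the following maps, where a superscript denotes the homology of the Borel construction:
\begin{equation*}
H_*^{\Mod_{g,1}}(\cA,\cA_\infty) \to H_*^{\Mod_{g,1}}(C\cC,\cC) \to H_*^{\Mod_g}(C\cC,\cC) \to H_*(C\Delta,\Delta)
\end{equation*}
The composition factors through $f_*$, so it suffices to show that each of the three maps is surjective.

The first is an isomorphism by Theorem \ref{Harer_thm}. By the Birman exact sequence, the second is induced by an oriented bundle with fiber $\Sigma_g$. Its composition with the transfer is multiplication by $2-2g \neq 0$, so it is surjective.

For the third, let $\overline{\cT}$ be Harvey's bordification of Teichm\"uller space \cite{Hrv81}. This is a contractible manifold with corners, with a proper action of $\Mod_g$. Its boundary faces are contractible and are indexed by the simplices of $\cC$. The quotient $\overline{\cT}/\Mod_g$ is the real oriented blow-up of the Deligne-Mumford compactification along its boundary. An invariant partition of unity on collars of the faces gives an equivariant nerve map $(\overline{\cT},\partial \overline{\cT}) \to (C\cC,\cC)$. On quotients, this is the map from a normal crossing compactification to the cone on its dual complex. Since the stabilizers are finite, $H_*^{\Mod_g}(\overline{\cT},\partial \overline{\cT})$ is dual to $H_c^*(\cM_g)$. Thus the composition
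\begin{equation*}
H_*^{\Mod_g}(\overline{\cT},\partial \overline{\cT}) \, \longrightarrow \, H_*^{\Mod_g}(C\cC,\cC) \, \longrightarrow \, H_*(C\Delta,\Delta)
\end{equation*}
is the transpose of the injection in Theorem \ref{CGP_thm}(2), and is therefore surjective.
\end{proof}

\begin{prop} \label{factorization_prop}
For any cycle $z \in \sR_v$, the class $\kappa[z]$ is represented by $\tau(\rho(z))$.
\end{prop}

\begin{proof}
Let $S$ be a filling system with dual graph $R$. The barycentric subdivision of the oriented simplex $S$ is
\begin{equation*}
\sum_{\prec} \, \sgn(\prec) \, ( \, S \setminus X_0 \, , \, S \setminus X_1 \, , \, \ldots \, , \, S \setminus X_{v-1} \, )
\end{equation*}
where $\prec$ runs over the total orders on $E(R)$, and $X_j$ is as in Section \ref{Reeb_sec}. Let $s_\prec$ be the singular simplex in $C\Delta$ obtained by applying $f$ to the summand of $\prec$. Its $j$-th vertex is the average of the essential circles of $X_j$. In particular, its zeroth vertex is the cone point.

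If $G^\circ_\prec$ is not admissible, then $s_\prec$ is degenerate by Lemma \ref{dichotomy}(1). If $G^\circ_\prec$ is admissible, then by Lemma \ref{dichotomy}(2) the zeroth face of $s_\prec$ is $\sigma_{G^\circ_\prec,\prec}$. The other faces contain the cone point, so they do not lie in $\Delta$.

Now take the linear combination of these chains given by $z$. Since $z$ is a cycle in \eqref{arc_chains}, the boundary of this combination lies in $S_{v-2}(\Delta)$, and it represents $\kappa[z]$. Hence the faces that contain the cone point cancel, and what remains from each $R$ is
\begin{equation*}
\sum_{\prec \, : \, G^\circ_\prec \text{ admissible}} \sgn(\prec) \, \sigma_{G^\circ_\prec,\prec}
\end{equation*}
The orders in the class of one Reeb graph are exactly its linear extensions. Hence this sum is $\tau(\rho(R))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cohom_intro}]
Let $m = k+2$ and $v = 2g+k+1$, so that $v \leq N$. By Lemma \ref{tau_lemma}, we have maps
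\begin{equation} \label{two_maps}
H^{v-2}(\Delta,\Delta^{\lw}) \, \xrightarrow{\, \tau^* \,} \, H^v(\sO^\bullet) \, \xrightarrow{\, [\Gamma] \mapsto [c_\Gamma] \,} \, H^m(L_N,L_N)
\end{equation}
Let $\alpha$ be a cocycle that represents a non-zero class on the left, and put $\Gamma = \alpha \circ \tau$. By Proposition \ref{surjective_prop}, there is a cycle $z \in \sR_v$ with $\alpha(\kappa[z]) \neq 0$. By Propositions \ref{evaluation_prop} and \ref{factorization_prop}, we have
\begin{equation*}
\epsilon ( c_\Gamma ( \overline{w}(z) ) ) \, = \, \alpha(\tau(\rho(z))) \, = \, \alpha(\kappa[z]) \, \neq \, 0
\end{equation*}
By Proposition \ref{coboundary_prop}, $c_\Gamma$ is not a coboundary. Thus the composition \eqref{two_maps} is injective.

In particular, $\tau^*$ is injective. By Theorems \ref{CGP_thm}(1) and \ref{MW_thm}(1), its source and target both have the same finite dimension as $H^k(\GC_2)_g$. Hence $\tau^*$ is bijective, and the second map in \eqref{two_maps} is injective.
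\end{proof}

\section{Universal quantizations} \label{quant_sec}

In this section, Lie bialgebras over $\bK[[\hbar]]$ are topologically free, and tensor products are $\hbar$-adically completed. We write $\frb[[\hbar]]$ for the constant extension of a Lie bialgebra $\frb$ over $\bK$.

\begin{defn}
A \emph{universal quantization} is a functor $Q$ that sends a Lie bialgebra $(\frb,\mu,\delta)$ over $\bK[[\hbar]]$ to a quantized universal enveloping algebra with classical limit $\frb/\hbar\frb$. Its underlying module is the symmetric algebra of $\frb$, and its structure maps are given by universal formulas in $\mu$ and $\hbar\delta$ with coefficients in $\bK$. Two universal quantizations are \emph{equivalent} if they are related by an isomorphism that is given by such formulas, and whose term of degree zero in $\mu$ and $\delta$ is the identity.
\end{defn}

Let $\mathbb{A}$ be the group of automorphisms of the prop of Lie bialgebras, completed by loop order, that fix $\mu$ and $\delta$ modulo terms of positive loop order. An element $\theta \in \mathbb{A}$ sends a Lie bialgebra $\frb$ over $\bK[[\hbar]]$ to the Lie bialgebra $\theta\frb$ with the same underlying module, and with operations
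\begin{equation*}
\mu + \sum_{g \geq 1} \hbar^g \, \theta_g^{2,1} \qquad \text{and} \qquad \delta + \sum_{g \geq 1} \hbar^g \, \theta_g^{1,2}
\end{equation*}
where $\theta^{m,n}_g \in \Def_g^{m,n}$. This is functorial in $\frb$. We call $\theta$ \emph{inner} if it is conjugation by a series $\mathrm{id} + \sum_{g \geq 1} \hbar^g u_g$ with $u_g \in \Def_g^{1,1}$. In that case, $Q \circ \theta$ is equivalent to $Q$ for every $Q$. The quotient of $\mathbb{A}$ by the inner automorphisms is $\GRT_1$ \cite{MW18}.

\begin{thm}[\cite{EK96, EK98, EE05, Enr05}] \label{EK_thm}
Universal quantizations exist. Each of them is an equivalence of categories between Lie bialgebras over $\bK[[\hbar]]$ and quantized universal enveloping algebras. If $Q$ and $Q'$ are two of them, then $Q'$ is equivalent to $Q \circ \theta$ for some $\theta \in \mathbb{A}$.
\end{thm}

Suppose that the terms $\theta_j = (\theta_j^{2,1},\theta_j^{1,2})$ vanish for $j < g$. Then the coefficient of $\hbar^g$ in the axioms of a Lie bialgebra says that $\theta_g$ is a cocycle in $\Def_g$. We say that $\theta$ has \emph{order $g$} if this cocycle is not a coboundary. By Theorem \ref{MW_thm}(3), this forces $g \geq 2$.

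\begin{lem} \label{order_lemma}
If $\theta$ is not inner, then its composition with a suitable inner automorphism has order $g$ for some $g$.
\end{lem}

\begin{proof}
If the first non-zero term $\theta_g$ is the coboundary of $u \in \Def_g^{1,1}$, then conjugation by $\mathrm{id} \pm \hbar^g u$ removes it. Repeat this. If the process does not stop at a term that is not a coboundary, then the product of these conjugations converges, and $\theta$ is inner.
\end{proof}

\begin{prop} \label{free_prop}
Suppose that $\theta$ has order $g$ and that $N \geq 2g+1$. Then $\theta (L_N[[\hbar]])$ is not isomorphic to $L_N[[\hbar]]$, even as a Lie algebra over $\bK[[\hbar]]$.
\end{prop}

\begin{proof}
The bracket of $\theta (L_N[[\hbar]])$ is $\mu + \hbar^g c$ modulo $\hbar^{g+1}$, where $c$ is the value of $\theta_g^{2,1}$ on $L_N$. By Theorem \ref{MW_thm}(2), the cocycle $\theta_g$ is cohomologous to $F(\Gamma)$ for some $\Gamma$ with non-zero class in $H^{2g+1}(\sO^\bullet)$. Hence $[c] = [c_\Gamma]$, and this is non-zero in $H^2(L_N,L_N)$ by Theorem \ref{cohom_intro}.

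Suppose that $\varphi : \theta (L_N[[\hbar]]) \to L_N[[\hbar]]$ is an isomorphism of Lie algebras. Its reduction modulo $\hbar$ is an automorphism of the Lie algebra $L_N$. After composing with the inverse of this automorphism, we may assume that $\varphi = \mathrm{id} + \hbar^j u$ modulo $\hbar^{j+1}$, for some $j \geq 1$.

If $j < g$, then $u$ is a derivation of $L_N$. Then $\exp(-\hbar^j u)$ is an automorphism of the Lie algebra $L_N[[\hbar]]$, and composing with it increases $j$. Thus we may assume that $j = g$. The coefficient of $\hbar^g$ in the condition that $\varphi$ preserves brackets is then
\begin{equation*}
c(a,b) \, = \, [u(a),b] + [a,u(b)] - u([a,b])
\end{equation*}
This says that $c$ is a coboundary, which is a contradiction.
\end{proof}

Together with Lemma \ref{order_lemma}, this shows that the isomorphism class of $L_\infty[[\hbar]]$ has trivial stabilizer in $\GRT_1$.

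\begin{proof}[Proof of Theorem \ref{quant_intro}]
For (1), we may assume by Theorem \ref{EK_thm} that $Q' = Q \circ \theta$. Since $Q$ is an equivalence of categories, an isomorphism $Q'(L_\infty) \cong Q(L_\infty)$ comes from an isomorphism $\theta(L_\infty[[\hbar]]) \cong L_\infty[[\hbar]]$. Composing $\theta$ with an inner automorphism does not change the isomorphism class of the left hand side. By Lemma \ref{order_lemma} and Proposition \ref{free_prop}, $\theta$ is therefore inner, so that $Q'$ is equivalent to $Q$.

For (2), let $D \in \Def_3^{2,1} \oplus \Def_3^{1,2}$ be a cocycle whose class corresponds to the tetrahedron under Theorem \ref{MW_thm}. It is a derivation of the prop of Lie bialgebras that raises the loop order by $3$. Put $\theta(t) := \exp(tD) \in \mathbb{A}$ and $Q_t := Q \circ \theta(t)$. An isomorphism $Q_t(L_N) \cong Q_s(L_N)$ gives an isomorphism $\theta(t)(L_N[[\hbar]]) \cong \theta(s)(L_N[[\hbar]])$. Applying the functor $\theta(-s)$, we obtain $\theta(t-s)(L_N[[\hbar]]) \cong L_N[[\hbar]]$. If $t \neq s$, then $\theta(t-s)$ has order $3$, and this contradicts Proposition \ref{free_prop} for $N \geq 7$.
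\end{proof}

\begin{rem}
Necklace Lie bialgebras also have an explicit combinatorial quantization, due to Schedler \cite{Sch05}, and one may ask whether it agrees with a universal one. By Theorem \ref{quant_intro}, any given quantization of $L_\infty$ is produced by at most one equivalence class of universal quantizations.
\end{rem}

\begin{rem}
Theorem \ref{quant_intro} is about the $\GRT_1$-torsor of all universal quantizations. Under any identification of this torsor with that of Drinfeld associators, as in \cite{MW20}, distinct associators give non-isomorphic quantizations of $L_\infty$. The particular construction of \cite{EK96} gives a map from associators to universal quantizations, and we do not prove here that this map is such an identification. For that construction, the theorem says that two associators give isomorphic quantizations of $L_\infty$ only if they give equivalent functors.
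\end{rem}

\end{document}
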